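\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\Rm}{R_{\max}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{\textbf{Extinction for the Logarithmic Fast Diffusion Equation in the plane:\\ cigars, tails and the Global Harnack Principle}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how maximal solutions of $u_t=\Delta\log u$ in $\RR^2$ with integrable data vanish at their extinction time $T$. These solutions are the complete Ricci flows of finite area on the plane. King predicted in 1993 that they look like a cigar soliton glued to a hyperbolic cusp, with curvature of order $(T-t)^{-2}$. This has been proved for compactly supported data and for some classes of data that are radial near infinity.

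We prove that \emph{the cigar forms for every integrable datum}, and that the maximal curvature is always at least $(2T-o(1))(T-t)^{-2}$. The rest of the prediction depends on the tail of the datum. \emph{The curvature is $O((T-t)^{-2})$ if and only if $\int_{|x|>r}u_0=O(1/\log r)$}, and this happens exactly when the solution is trapped between two multiples of King's profile (Global Harnack Principle). \emph{The solution converges to a multiple of that profile uniformly in relative error if and only if $\log r\int_{|x|>r}u_0$ has a finite limit.} The limit determines the constant in the curvature rate. Without a tail condition, no function of time bounds the curvature of all solutions.
\end{abstract}

\noindent{\sc Keywords.} Logarithmic fast diffusion; Ricci flow on surfaces; Type II singularities; Global Harnack Principle; Tail behaviour.

\noindent{\sc Mathematics Subject Classification.} 35B40, 35B45, 35K55, 35K67, 53E20.

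\section{Introduction and Main Results}

This paper is about the extinction of solutions to
\begin{equation}\label{CP}\tag{CP}
u_t=\Delta\log u\quad\text{in }\RR^2\times(0,T),\qquad u(\cdot,0)=u_0\in L^1_+(\RR^2).
\end{equation}
The equation says that the metric $u|dx|^2$ moves by Ricci flow. By work of Giesen and Topping \cite{GT}, the instantaneously complete Ricci flow on a connected surface has a finite life span in only three cases: the sphere, the projective plane, and the conformal plane with finite area. In the first two it shrinks to a round point, as shown by Hamilton and Chow \cite{Ham,Chow}. Problem \eqref{CP} is the third case.

King \cite{King} analysed this case by matched asymptotics. He found a cigar soliton in an inner region, a cusp in an outer region, and curvature of order $(T-t)^{-2}$. The existing proofs of this picture, recalled below, need strong assumptions on the datum at infinity. Two questions remain.
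\begin{center}
\textit{$Q_1$: Does every solution of finite mass vanish like a cigar?}\\[1mm]
\textit{$Q_2$: For which data are King's rate and King's profile correct, on the whole plane?}
\end{center}
We show that the answer to $Q_1$ is yes. This settles the one remaining case of finite time extinction for the Ricci flow on surfaces.

For $Q_2$ we use an idea of Bonforte and Simonov \cite{BS}, who studied the large time behaviour of $u_t=\Delta u^m$ for $d\ge3$ and $\frac{d-2}{d}<m<1$. They found that a single \emph{integral} condition on the tail of the datum is necessary and sufficient for two-sided \emph{pointwise} bounds by Barenblatt solutions, and hence for convergence in relative error. We show that an integral condition also governs the singularity of \eqref{CP}. It splits $L^1_+(\RR^2)$ into a class $\X$, where King's rate holds, and its complement $\X^c$, where the blow-up is faster.

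\subsection{The setting and the statement of the Main Results}

\head{Maximal solutions.} Let $0\le u_0\in L^1(\RR^2)$ and $T=\frac1{4\pi}\int u_0>0$. There is a unique smooth positive solution $u\in C([0,T);L^1(\RR^2))$ of \eqref{CP} whose metric is complete for $0<t<T$. It is called the maximal solution; see \cite{DP95,VER,GT,TY21,TY24}. It satisfies
\begin{equation}\label{mass}
\int_{\RR^2}u(x,t)\,dx=4\pi(T-t),
\end{equation}
and the Aronson--B\'enilan inequality (see \cite{Chen} for complete flows)
\begin{equation}\label{AB}
u_t\le u/t,\qquad\text{that is, $u/t$ is nonincreasing in $t$.}
\end{equation}
Throughout, $u$ is this solution, and \eqref{mass}--\eqref{AB} are the only special properties of it that we use. The scalar curvature is $R=-u_t/u$, and $\Rm(t)=\sup_xR(x,t)$.

\head{The cigar, the cusp and King's profile.} The cigar $(|x|^2+e^{4t})^{-1}$ and the cusps $2(t+a)/(|x|^2\log^2|x|)$ are explicit solutions. We join the two shapes in the function
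\[
\K_\lambda(x)=\frac{1}{(|x|^2+\lambda^2)\log^2(|x|^2+\lambda^2)},\qquad\lambda>1,
\]
which we call King's profile. It is not a solution. Whenever $R(0,t)>0$ we set
\begin{equation}\label{scales}
W(t)=\frac4{R(0,t)},\qquad \lambda(t)=\Big(\frac{W(t)}{u(0,t)}\Big)^{1/2},\qquad \rho(t)=\log\lambda(t).
\end{equation}

\head{The Tail Condition.} We say that $f\in L^1_+(\RR^2)$ belongs to $\X$ if
\begin{equation}\label{TC}\tag{TC}
\sup_{r\ge e}\ \log r\int_{|x|>r}f\,dx<\infty .
\end{equation}

\head{The space $L^1_+$: affirmative answer to $Q_1$.}
Daskalopoulos and Hamilton \cite{DH} proved $\Rm\asymp(T-t)^{-2}$ under a pointwise decay assumption on the datum. Convergence to the cigar and to the cusp was proved by Daskalopoulos and del Pino \cite{DP07} for a class of radial data, and by Daskalopoulos and Sesum \cite{DS10} for compactly supported data. Hui \cite{Hui} treated bounded data that are radial and decreasing outside a ball and satisfy decay conditions. To our knowledge, nothing was known about the profile for general integrable data.

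\begin{thm}[Universality of the cigar]\label{T1}
For every nonzero $u_0\in L^1_+(\RR^2)$ we have $R(0,t)>0$ for $t$ close to $T$, and
\begin{equation}\label{cigar}
\frac{\lambda(t)^2}{W(t)}\,u\big(\lambda(t)x,\,t+W(t)\tau\big)\xrightarrow[t\to T]{}\frac1{|x|^2+e^{4\tau}}\qquad\text{in }C^\infty_\loc(\RR^2\times\RR).
\end{equation}
Moreover,
\begin{equation}\label{minrate}
\lim_{t\to T}\frac{\Rm(t)}{R(0,t)}=1,\qquad \liminf_{t\to T}\,(T-t)^2R(0,t)\ge2T .
\end{equation}
\end{thm}

\head{The space $\X$: answer to $Q_2$.} The next two results give necessary and sufficient conditions.

\begin{thm}[Characterization of the Global Harnack Principle and of King's rate]\label{T2}
The following are equivalent.
\begin{itemize}
\item[(i)] $u_0\in\X$.
\item[(ii)] There are $C\ge1$ and $t_0<T$ such that
\begin{equation}\label{GHP}\tag{GHP}
C^{-1}\K_{\lambda(t)}(x)\le u(x,t)\le C\,\K_{\lambda(t)}(x)\qquad\text{for all }x\in\RR^2,\ t_0\le t<T .
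\end{equation}
\item[(iii)] $\limsup_{t\to T}(T-t)^2\Rm(t)<\infty$.
\end{itemize}
\end{thm}

\begin{thm}[Characterization of the convergence in relative error]\label{T3}
Let $a\ge0$. The following are equivalent.
\begin{itemize}
\item[(i)] $\displaystyle\lim_{r\to\infty}\log r\int_{|x|>r}u_0\,dx=4\pi a$.
\item[(ii)] $\displaystyle\lim_{t\to T}\Big\|\frac{u(\cdot,t)}{8(T+a)\K_{\lambda(t)}}-1\Big\|_{L^\infty(\RR^2)}=0$.
\item[(iii)] $\displaystyle\lim_{t\to T}(T-t)^2\Rm(t)=2(T+a)$.
\end{itemize}
In this case $(T-t)\log\lambda(t)\to T+a$.
\end{thm}

\begin{rem}
The case $a=0$ shows that the constant $2T$ in \eqref{minrate} is sharp, and identifies all data for which $(T-t)^2\Rm\to2T$. For data that are pointwise asymptotic to a cusp, the constant $T+a$ already appears in \cite{DP07,Hui}. Condition (i) requires no symmetry and no pointwise bound. For instance, it holds with $a=0$ if $u_0$ puts mass $4^{-k}$, in an arbitrary way, in unit discs centred at points $x_k$ with $\log|x_k|=2^k$. The earlier results treat the inner and outer regions separately, while (ii) also covers the region between them.
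\end{rem}

\head{The space $\X^c$: faster blow-up.} Outside $\X$ the cigar still forms, but the rest of the picture fails.

\begin{thm}[Fat tails]\label{T4}
If $u_0\in\X^c$, then $\limsup_{t\to T}(T-t)^2\Rm(t)=\infty$, and $u(\cdot,t)/\K_\lambda$ is unbounded for every $t\in(0,T)$ and $\lambda>1$. Moreover, for every $T>0$ and every nondecreasing $\phi:(0,T)\to[1,\infty)$ there is a smooth positive radial datum of mass $4\pi T$ such that
\[
\limsup_{t\to T}\Rm(t)/\phi(t)=\infty .
\]
\end{thm}

We do not determine the exact rate for individual data in $\X^c$.

\subsection{The method and its sources}

The scheme of \cite{BS} has three parts. Every solution has a minimal tail. An inequality of Herrero--Pierre type \cite{HP} on complements of balls carries the tail condition forward and backward in time. Finally, a smoothing effect turns the integral condition into a pointwise bound. Here these parts are Corollary \ref{C:tails}, Lemma \ref{L:HP} and the second inequality in \eqref{smooth}.

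In \cite{BS} the bounds are then propagated in time by comparison with Barenblatt solutions. No such barriers are available for \eqref{CP}. We use instead differential inequalities for circular means, and the maximum principle for $\Delta(1/u)$, which is Hamilton's quantity $R+|\nabla f|^2$ from \cite{Ham}.

For Theorem \ref{T1} we rescale around the smallest disc that carries half of the total curvature. This avoids the reflection arguments of \cite{DS10,Hui}, which are not available for general data. Compactness comes from the inequality of Brezis and Merle \cite{BM} and an integration in time, a device close to that of Topping and Yin \cite{TY17}. The limit is identified by the following known result. It was proved by Daskalopoulos and Sesum \cite{DS06} under a finite width assumption, which Chu \cite{Chu} showed to be automatic.

\begin{thm}[\cite{DS06,Chu}]\label{TA}
Let $U$ be a smooth positive solution of $U_\tau=\Delta\log U$ in $\RR^2\times\RR$. Suppose that its metric is complete at all times and not flat, and that its curvature is nonnegative and bounded on every compact time interval. Then $U=\alpha/(|x-x_0|^2+\delta e^{4\tau/\alpha})$ for some $\alpha,\delta>0$ and $x_0\in\RR^2$.
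\end{thm}

\head{Organization of the paper.} Section \ref{S2} deals with arbitrary integrable data and proves Theorem \ref{T1}. Section \ref{S3} proves Theorems \ref{T2} and \ref{T3}, and Section \ref{S4} proves Theorem \ref{T4}. The compactness lemma is in the Appendix.

\head{Notations.} The constants $c,C>0$ may depend on the solution. We write $f\asymp g$ if $cg\le f\le Cg$, and $f\sim g$ if $f/g\to1$. By \emph{interior estimates} we mean the following consequence of the Krylov--Safonov and Schauder theories. If a solution lies between two positive constants in a parabolic cylinder, then all its derivatives are bounded in any smaller cylinder with the same top.

\section{Initial data in $L^1_+(\RR^2)$. Convergence to the cigar}\label{S2}

\subsection{Universal bounds for circular means}

Write $x=e^s(\cos\theta,\sin\theta)$ and $v(s,\theta,t)=|x|^2u(x,t)$, so that $v_t=(\partial_s^2+\partial_\theta^2)\log v$. Set
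\[
\bar v=\frac1{2\pi}\int_0^{2\pi}v\,d\theta,\qquad L=\frac1{2\pi}\int_0^{2\pi}\log v\,d\theta,\qquad F=L_s,\qquad M(s,t)=\int_s^\infty\bar v=\frac1{2\pi}\int_{|x|>e^s}u,
\]
and $M_0=M(\cdot,0)$. Then \eqref{TC} for $u_0$ says that $sM_0(s)$ is bounded for $s\ge1$. We have $e^L\le\bar v$ by Jensen's inequality, and $L_{ss}=\bar v_t\le\bar v/t$ by \eqref{AB}. We also use the curvature density
\[
\omega=u/t-u_t=(R+1/t)\,u\ge0 .
\]

\begin{lem}\label{L:basic}
For every $t\in(0,T)$ and $s\in\RR$,
\begin{gather}
M_t=-F,\qquad \frac1{2\pi}\int_{|x|>e^s}\omega=F+\frac Mt,\qquad\int_{\RR^2}\omega=\frac{4\pi T}t,\label{flux}\\
F\ge-\frac Mt,\qquad e^L\le\frac{M^2}{2t},\label{smooth}\\
\log u(x,t)=\frac1{2\pi}\int_{|z|=1}\log u(z,t)+\frac1{2\pi}\int_{\RR^2}\log\frac{|x-z|}{\max(1,|z|)}\,u_t(z,t)\,dz .\label{rep}
\end{gather}
\end{lem}

\begin{proof}
The divergence theorem gives $\frac1{2\pi}\int_{|x|<e^s}u_t=F-2$. With \eqref{mass} this yields $M_t=-F$ and
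\[
\frac1{2\pi}\int_{|x|<e^s}\omega=\frac{2T}t-G,\qquad G:=F+\frac Mt .
\]
So $G$ decreases, as $s\to\infty$, to a limit $G_\infty(t)\ge-\infty$. Since $(M/t)_t=-G/t$ and $M\to0$, monotone convergence shows that $G_\infty(t)/t$ has zero integral over every compact subinterval of $(0,T)$. Also $G_\infty=\lim_{s\to\infty}L/s$ is nonincreasing in $t$, by \eqref{AB}. Hence $G_\infty\equiv0$. This proves \eqref{flux} and $F\ge-M/t$. Next,
\[
\Big(e^L-\frac{M^2}{2t}\Big)_s=e^LF+\frac{M\bar v}t\ge\frac Mt\,(\bar v-e^L)\ge0 .
\]
Since $e^L\le\bar v$ is integrable, $\liminf_{s\to\infty}e^L=0$, and \eqref{smooth} follows.

Let $N$ be the last term of \eqref{rep}. Since $u_t\in L^1$, we have $\int_{B_r}|N|\le Cr^2\log r$ for $r\ge2$. The function $\log u-N$ is harmonic and bounded above by $u+|N|$. Its positive part therefore grows at most logarithmically, so the function is constant. The constant is the stated one because $N$ has zero mean on the unit circle.
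\end{proof}

We record some consequences. First,
\begin{equation}\label{ut}
\int u_t=-4\pi,\qquad\int(u_t)_+\le\frac{4\pi(T-t)}t,\qquad\int|u_t|\le\frac{8\pi T}{t}.
\end{equation}
Second, $F\to0$ as $s\to\infty$. By Dini's theorem, $\int_{|x|>e^s}(u+\omega)\to0$ locally uniformly in $t\in(0,T)$. Third, the kernel in \eqref{rep} is a continuous function of $z$ with values in $L^1_\loc(dx)$, and it vanishes as $z\to\infty$. So the potentials in \eqref{rep} converge in $L^1_\loc$ whenever the densities are bounded in $L^1$ and converge vaguely as measures. Finally, every rescaling
\begin{equation}\label{resc}
U(x,\tau)=\frac{r^2}{w}\,u(x_0+rx,\,t_0+w\tau)
\end{equation}
solves the equation, has curvature $wR$, satisfies \eqref{rep}, and leaves the integrals in \eqref{ut} unchanged.

\begin{lem}\label{L:lip}
Fix $t$ and suppose that $\bar v\le2e^L$ on $[s_1,\infty)$. Then $p=e^{-L/2}$ satisfies $p_s\le t^{-1/2}$ on $[s_1,\infty)$. Moreover $|p_s|\le t^{-1/2}$ at every $s>s_1$ with $p(s)>p(s_1)$.
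\end{lem}

\begin{proof}
The inequality $|p_s|\le t^{-1/2}$ means that $H:=F^2-4e^L/t\le0$. We have $H_s=2F\,(L_{ss}-2e^L/t)$, and the last factor is nonpositive. If $F(s)<0$, then $H$ is nondecreasing from $s$ up to the next zero of $F$, or up to infinity, where $F\to0$. So $H(s)\le0$. If $F(s)>0$ and $p(s)>p(s_1)$, then $F$ has a last zero in $(s_1,s)$, and $H$ is nonincreasing from there to $s$. Again $H(s)\le0$.
\end{proof}

The next estimate works in both directions of time.

\begin{lem}[Herrero--Pierre inequality]\label{L:HP}
Let $\zeta\in C^2(\RR;[0,1])$ vanish near $-\infty$, with $\zeta'$ supported in a compact interval $I_0$. Let $\ell>0$, $s_0\in\RR$, $A\ge1$, and suppose that $e^{L(\cdot,t)}\ge1/(A\ell^2)$ on $I=s_0+\ell I_0$. Put
\[
J(\tau)=\ell\int\bar v(s,\tau)\,\zeta\Big(\frac{s-s_0}\ell\Big)^4ds .
\]
Then $1+J(\tau)\le C(1+J(\tau'))$ for all $\tau,\tau'\in[0,t]$, with $C=C(\zeta,I_0,A,T)$. In particular, if $e^{L(\cdot,t)}\ge1/(A\ell^2)$ on $[\ell,2\ell]$, then
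\begin{equation}\label{HP}
\ell M(2\ell,\tau)\le C\big(1+\ell M(\ell,\tau')\big)\qquad\text{for all }\tau,\tau'\in[0,t].
\end{equation}
\end{lem}

\begin{proof}
Let $\eta(s)=\zeta((s-s_0)/\ell)^4$. Then $J=\ell\int M\eta'$, so \eqref{flux} gives $J'=\ell\int(L+2\log\ell)\,\eta''$. On $I$, by \eqref{AB} and Jensen's inequality,
\[
-\log(At/\tau)\le L(s,\tau)+2\log\ell\le\log(\ell^2\bar v)\le2\ell\,\bar v^{1/2}.
\]
Since $|\eta''|\le C\ell^{-2}\eta^{1/2}\chi_I$, the Cauchy--Schwarz inequality yields $|J'|\le C\log(At/\tau)+C\sqrt J$. So the derivative of $\sqrt{1+J}$ has a bounded integral over $(0,t)$, and $J$ is continuous at $0$. For \eqref{HP}, take $s_0=0$ and $\zeta$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.
\end{proof}

\subsection{The inner region}

\begin{prop}\label{P:cigar}
For $t$ close to $T$ we have $R(0,t)>0$, and \eqref{cigar} holds. As $t\to T$,
\begin{equation}\label{speed}
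\rho'(t)\sim\tfrac12R(0,t),\qquad\liminf\,(T-t)^2R(0,t)\ge2T,\qquad\liminf\,(T-t)\rho(t)\ge T .
\end{equation}
\end{prop}

\begin{proof}
We first prove convergence around a moving centre. We then show that this centre can be replaced by the origin.

\step{Choice of the scales.} For $t>4T/5$ the mass of $\omega(t)$ lies in $(4\pi,5\pi)$. Among the discs of $\omega(t)$-mass $2\pi$, choose one of least radius, with radius $r(t)$ and centre $x(t)$. Let $w(t)$ be $2r(t)^2$ times the exponential of the mean of $\log u(\cdot,t)$ on its boundary. By \eqref{smooth}, with the origin moved to $x(t)$,
\[
w(t)\le4(T-t)^2/t .
\]
Let $t_k\to T$, and let $U_k$ be the rescaling \eqref{resc} with parameters $x(t_k)$, $r(t_k)$, $t_k$, $w(t_k)$. It is defined on time intervals that exhaust $\RR$. The mean of $\log U_k(\cdot,0)$ on the unit circle is $-\log2$.

\step{Compactness.} By \eqref{AB} and \eqref{ut}, hypothesis (a) of Lemma \ref{L:comp} holds with $D=\RR^2$, and $\int(\partial_\tau U_k)_+\to0$ at each time. By \eqref{rep}, a subsequence of $\log U_k(\cdot,0)$ converges in $L^1_\loc$ to a superharmonic function $f$. By the minimality of $r(t_k)$, the atoms of $-\Delta f$ have mass at most $2\pi$. So Lemma \ref{L:comp} applies, and a subsequence of $U_k$ converges smoothly for $\tau\le0$ to a positive solution $U$.

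Formula \eqref{rep} passes to the limit, and $U_\tau\le0$, $\int|U_\tau|\le4\pi$. The kernel in \eqref{rep} is at most $\log(1+|x|)$. Hence, at each time,
\begin{equation}\label{compl}
U(x,\tau)\ge c(\tau)(1+|x|)^{-2},\qquad c(\tau)>0.
\end{equation}

Now fix $\tau_0>0$. The function $U(\cdot,0)$ has infinite integral, and the mass of $U_k$ in any disc decreases at rate at most $5\pi$. So $U_k(\cdot,\tau_0)$ has mass at least $1$ in some fixed disc, for large $k$. It is also locally uniformly bounded, by \eqref{AB}. These two facts force the constant term in \eqref{rep} to stay bounded. Thus a subsequence of $\log U_k(\cdot,\tau_0)$ converges in $L^1_\loc$ to a function that is locally bounded above, whose Laplacian therefore has no atoms. We apply Lemma \ref{L:comp} with final time $\tau_0$ and let $\tau_0\to\infty$. This extends $U$, the convergence and the properties just listed to all $\tau\in\RR$.

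\step{The limit is the cigar.} The solution $U$ has nonnegative curvature and is complete by \eqref{compl}. It is not flat, since $\int_{B_1}|U_\tau(\cdot,0)|=2\pi$.

We check that its curvature $R_U$ is bounded on each $\RR^2\times[\tau_0-n,\tau_0]$. Let $r_j\to\infty$, and let $w_j$ be $r_j^2$ times the exponential of the mean of $\log U(\cdot,\tau_0)$ on $|x|=r_j$. Then $w_j\ge c>0$ by \eqref{compl}. Put $U^j(x,\tau)=r_j^2w_j^{-1}U(r_jx,\tau_0+w_j\tau)$. The measures $\partial_\tau U^j(\cdot,0)$ concentrate at the origin. By \eqref{rep}, $\log U^j(\cdot,0)$ converges in $L^1_\loc$ to a multiple of $\log|x|$. By Lemma \ref{L:comp} in $D=\RR^2\setminus\{0\}$, the curvature of $U^j$ is bounded on $\{|x|=1\}\times[-n/c,0]$. So $R_U\le C/w_j\le C/c$ on $\{|x|=r_j\}\times[\tau_0-n,\tau_0]$. The sequence $r_j$ was arbitrary, so $R_U$ is bounded as claimed.

Theorem \ref{TA} now gives $U=\alpha/(|x-x_0|^2+\delta e^{4\tau/\alpha})$. For this function, the smallest disc of $|U_\tau(\cdot,0)|$-mass $2\pi$ is unique and equals $B_{\sqrt\delta}(x_0)$. By construction, $B_1$ has mass $2\pi$ and no disc of smaller radius has larger mass. So $x_0=0$ and $\delta=1$. The normalization on the unit circle gives $\alpha=1$. The limit does not depend on the sequence, so the convergence holds as $t\to T$.

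\step{The centre is negligible.} Put $q(t)=|x(t)|/r(t)$ and $t'=t-w(t)$. Rescaled with the parameters of time $t$, the density $\omega(t')$ converges to $|U_\tau(\cdot,-1)|$ locally uniformly. It also converges in $L^1$, since its mass tends to $4\pi$. By uniqueness of the smallest disc for the limit, $r(t')/r(t)\to e^{-2}$ and $|x(t')-x(t)|/r(t)\to0$. Hence
\begin{equation}\label{q}
q(t)\le\tfrac12q(t')+o(1)\qquad\text{as }t\to T.
\end{equation}
The function $q$ is bounded on compact subintervals of $(4T/5,T)$. Indeed, on such an interval there is $r_0$ such that $\omega(t)$ has mass less than $2\pi$ outside $B_{r_0}$. Then $r(t)\le r_0$ and $|x(t)|\le2r_0$, and $r(t)\ge c$ because $\omega$ is locally bounded. Since $t'<t$ and $t'\to T$, inequality \eqref{q} shows first that $q$ is bounded near $T$, and then that $q\to0$.

\step{Conclusion.} We may therefore replace $x(t)$ by $0$. Evaluating the convergence at $(x,\tau)=(0,0)$ gives
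\[
wR(0,t)\to4,\qquad r^2u(0,t)/w\to1,\qquad w^2R_t(0,t)\to0.
\]
Hence $W\sim w$, $\lambda\sim r$ and $W'\to0$. This proves \eqref{cigar} and $2\rho'=W'/W+R(0,t)\sim R(0,t)$. For each fixed $K$, \eqref{cigar} gives
\begin{equation}\label{edge}
e^{L(\rho(t)+K,\,t)}\sim\frac{W(t)}{1+e^{-2K}},\qquad M(\rho(t)+K,t)=2(T-t)-O(W(t)).
\end{equation}
By \eqref{smooth}, $e^L\le2(T-t)^2/t$ everywhere. Letting $K\to\infty$ in \eqref{edge}, we get $\limsup W/(T-t)^2\le2/T$, which is the second claim in \eqref{speed}. The third follows by integration.
\end{proof}

\subsection{The outer region. Minimal tails and end of the proof of Theorem \ref{T1}}

Far from the cigar, the metric is close to a flat cylinder.

\begin{lem}\label{L:neck}
Let $\eta>0$. The estimate
\begin{equation}\label{neck}
\|\log v(\cdot,\cdot,t)-L(s,t)\|_{C^2([s-1,s+1]\times\mathbb S^1)}\le\eta
\end{equation}
holds in both of the following cases:
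\begin{itemize}
\item[(a)] $t\in(0,T)$ is fixed and $s\ge S(\eta,t)$;
\item[(b)] $t\ge t(\eta)$ and $s\ge\rho(t)+K(\eta)$, for some $t(\eta)<T$ and $K(\eta)>0$.
\end{itemize}
\end{lem}

\begin{proof}
Otherwise \eqref{neck} fails along a sequence $(s_k,t_k)$. Either $t_k$ is constant and $s_k\to\infty$, or $t_k\to T$ and $s_k-\rho(t_k)\to\infty$. In both cases
\[
\int_{|x|>\delta e^{s_k}}|u_t(\cdot,t_k)|\to0\qquad\text{for every }\delta>0 .
\]
In the second case this holds because, by \eqref{flux} and \eqref{cigar}, the mass of $\omega(t)$ outside $B_{n\lambda(t)}$ tends to $4\pi/(1+n^2)$ for every $n$.

Let $U_k$ be the rescaling \eqref{resc} with $x_0=0$, $r=e^{s_k}$, $t_0=t_k$ and $w=e^{L(s_k,t_k)}$. Here $w\to0$ by \eqref{smooth}. By \eqref{ut}, $\partial_\tau U_k(\cdot,0)$ converges vaguely to $-4\pi\delta_0$. So \eqref{rep} gives $\log U_k(\cdot,0)\to-2\log|x|$ in $L^1_\loc$. By Lemma \ref{L:comp} the convergence is smooth in $\RR^2\setminus\{0\}$, a contradiction.
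\end{proof}

If \eqref{neck} holds with $\eta=1/2$, then $e^L/2\le v\le2e^L$, so Lemma \ref{L:lip} can be used.

\begin{cor}[Minimal tails and invariance of $\X$]\label{C:tails}
For every $t\in(0,T)$ there is $c>0$ such that $e^{L(s,t)}\ge c/s^2$ for all large $s$. Moreover, $u(t)\in\X$ if and only if $u_0\in\X$. In that case there is $C_0$ such that
\begin{equation}\label{upper}
M(s,\tau)\le\frac{C_0}s,\qquad e^{L(s,\tau)}\le\frac{C_0^2}{2\tau s^2}\qquad\text{for all }s\ge1,\ 0<\tau<T.
\end{equation}
\end{cor}

\begin{proof}
Lemmas \ref{L:neck}(a) and \ref{L:lip} give the lower bound. Hence \eqref{HP} holds for all large $\ell$ with the same constant. This proves the equivalence, and also $M(s,\tau)\le C/s$ for $\tau\le t$. The bound extends to $\tau>t$ by \eqref{AB}. The bound on $e^L$ follows from \eqref{smooth}.
\end{proof}

From now on we fix $K\ge1$ and $t_1<T$ with the following properties for $t\ge t_1$. The function $\rho$ is increasing and $\rho\ge K$. Estimate \eqref{neck} holds with $\eta=1/2$ for $s\ge\rho(t)+K$. Finally, $e^{L(\rho(t)+K,t)}\ge W(t)/2$, which is possible by \eqref{edge}. Lemma \ref{L:lip} then gives
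\begin{equation}\label{lower}
e^{-L(s,t)/2}\le\Big(\frac2{W(t)}\Big)^{1/2}+\frac{s-\rho(t)}{\sqrt t}\qquad\text{for }t\ge t_1,\ s\ge\rho(t)+K .
\end{equation}

We shall also use the following observation. Regarding $v$ as periodic in $\theta$, the function $\ell^2v(s_0+\ell\xi_1,\ell\xi_2,t)$ solves the equation in the variables $(\xi,t)$ and has the same curvature as $u$. So interior estimates give
\begin{equation}\label{unwrap}
C^{-1}\le\ell^2v\le C\ \text{ for }|s-s_0|\le c\ell,\ t_0-c\le t\le t_0\qquad\Longrightarrow\qquad|R(s_0,\theta,t_0)|\le C',
\end{equation}
where $C'$ depends only on $c$ and $C$.

\begin{proof}[End of the proof of Theorem \ref{T1}]
It remains to show that $\Rm\sim R(0,t)$. Lemma \ref{L:neck} gives $|R|\ll1/v$, which is not enough where $v\ll W$. We treat that region first.

\step{Claim.} We have $|R(s_0,\theta,t_0)|\le C$ whenever $t_0\ge(t_1+T)/2$, $s_0\ge\rho(t_0)+K$ and $e^{L(s_0,t_0)}\le W(t_0)/8$.

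Let $p=e^{-L/2}$, $\ell=p(s_0,t_0)$, $\kappa=\sqrt{t_1}/4$ and $I=[s_0-\kappa\ell,s_0+\kappa\ell]$. Note that $p(\rho(t_0)+K,t_0)\le\ell/2$. By the second part of Lemma \ref{L:lip}, the interval $I$ lies to the right of $\rho(t_0)+K$, and $3\ell/4\le p(\cdot,t_0)\le5\ell/4$ on $I$. By \eqref{AB}, $\ell^2v\ge c$ on $I$ at all times $\tau\in[t_1,t_0]$. Lemma \ref{L:HP}, with a cutoff supported in $I$, gives
\[
\int_{|s-s_0|\le\kappa\ell/2}\bar v(s,\tau)\,ds\le C/\ell\qquad\text{for }t_1\le\tau\le t_0 .
\]
Since $\rho$ is increasing, Lemma \ref{L:lip} applies on $I$ at each of these times. For $|s-s_0|\le\kappa\ell/4$, writing $p=p(s,\tau)$, we obtain
\[
\frac C\ell\ge\int_0^{\kappa\ell/4}\frac{d\sigma}{(p+\sigma/\sqrt{t_1})^2}=\frac{\kappa\ell}{4p\,(p+\ell/16)} .
\]
Hence $p\ge c\ell$, and so $\ell^2v\le C$ there. The Claim follows from \eqref{unwrap}.

\step{Conclusion.} Let $\eta\in(0,1/2)$, let $K'=\max(K,K(\eta))$, and let $t$ be close to $T$. Where $s\le\rho+K'$, \eqref{cigar} gives $WR\le4+o(1)$. Where $s\ge\rho+K'$, either the Claim applies, or $v\ge W/16$. In the latter case \eqref{neck} gives $|R|\le C\eta/v\le C\eta/W$. Since $W\to0$ and $\eta$ is arbitrary, $W\Rm\to4$.
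\end{proof}

\section{Initial data in $\X$. Global Harnack Principle and convergence in relative error}\label{S3}

\subsection{Proof of Theorem \ref{T2}}

We need two estimates, both valid for all data. The first bounds the curvature at the tip in terms of the outer region.

\begin{lem}\label{L:h}
Let $h=\Delta(1/u)$ and let $S:[t_2,T)\to\RR$ be continuous, with $t_2>0$. There is $C$ such that, for $t_2\le t<T$,
\[
R(0,t)\le\max\Big\{C,\ \sup\big\{h(x,\tau):\ |x|=e^{S(\tau)},\ t_2\le\tau\le t\big\}\Big\}.
\]
Moreover, $|vh-4|\le C\eta$ wherever \eqref{neck} holds with $\eta\le1/2$.
\end{lem}

\begin{proof}
The function $P=1/u$ satisfies $P_t=P\Delta P-|\nabla P|^2$. Hence $R=P_t/P\le h$, and
\[
h_t=P\Delta h+(\Delta P)^2-2|D^2P|^2\le P\Delta h .
\]
The maximum principle in $\{|x|\le e^{S(\tau)},\ t_2\le\tau\le t\}$ gives the first claim. The second follows from the identity $vh=(2-\partial_s\log v)^2+(\partial_\theta\log v)^2-(\partial_s^2+\partial_\theta^2)\log v$.
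\end{proof}

The second estimate goes the other way. It bounds the tail of the datum in terms of the curvature.

\begin{lem}\label{L:back}
Let $\ell(t)=2\rho(t)+W(t)^{-1/2}$. Then $M_0(2\ell(t))\le C(T-t)$ for $t$ close to $T$.
\end{lem}

\begin{proof}
By \eqref{lower}, $e^{L(\cdot,t)}\ge c/\ell^2$ on $[\ell,2\ell]$. So \eqref{HP} and \eqref{mass} give $M_0(2\ell)\le C/\ell+C(T-t)$. Finally $1/\ell\le C(T-t)$ by \eqref{speed}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
\step{(i) implies (iii).} Let $S(t)=2C_0/(T-t)$, with $C_0$ as in \eqref{upper}. Then $M(S,t)\le(T-t)/2$. On the other hand, $M(\rho+K,t)\ge3(T-t)/2$ for $t$ close to $T$, by \eqref{edge} and \eqref{speed}. So $S>\rho+K$, and there is $s'\in[\rho+K,S]$ with
\[
\bar v(s',t)\ge(T-t)/S=c(T-t)^2.
\]
Lemma \ref{L:lip} carries this bound from $s'$ to $S$, and gives $e^{L(S,t)}\ge c(T-t)^2$. Hence $h\le C(T-t)^{-2}$ on the circle $|x|=e^{S(t)}$. Lemma \ref{L:h} and \eqref{minrate} give (iii).

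\step{(iii) implies (i).} By \eqref{speed},
\begin{equation}\label{comparable}
W\asymp(T-t)^2,\qquad\rho\asymp(T-t)^{-1}.
\end{equation}
So $\ell(t)\le C/(T-t)$, and Lemma \ref{L:back} gives $M_0(s)\le C/s$ for large $s$.

\step{(i) and (iii) imply (ii).} For $|x|\le e^K\lambda$, \eqref{cigar} and \eqref{comparable} give $u\asymp W/\lambda^2\asymp\K_\lambda$. For $s\ge\rho+K$ we have $|x|^2\K_\lambda\asymp s^{-2}$ and $v\asymp e^L$. Here $e^L\le C/s^2$ by \eqref{upper}, and $e^L\ge c/s^2$ by \eqref{lower} and \eqref{comparable}.

\step{(ii) implies (i).} By \eqref{GHP}, $u(t_0)\in\X$. Apply Corollary \ref{C:tails}.
\end{proof}

\subsection{The behaviour at infinity}

In this subsection $u_0\in\X$. We increase $t_1$ so that \eqref{GHP} holds for $t\ge t_1$, and we redefine $\rho(t)=\rho(t_1)$ for $t<t_1$. From \eqref{GHP}, \eqref{AB} and \eqref{upper},
\begin{equation}\label{Lbound}
|L(s,t)+2\log s|\le C+|\log t|\qquad\text{for }0<t<T,\ s\ge\rho(t).
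\end{equation}
For each $t_0\in(0,t_1]$, Lemma \ref{L:neck}(a) at time $t_0$, together with \eqref{AB} and \eqref{GHP}, gives the pointwise bounds
\begin{equation}\label{vbound}
C(t_0)^{-1}\le s^2v(s,\theta,t)\le C(t_0)\qquad\text{for }t_0\le t<T,\ s\ge\rho(t).
\end{equation}
Let $\eps>0$. By \eqref{unwrap} with $\ell=s_0$, we have $|R|\le C_\eps$ for $t\ge t_1$ and $s\ge(1+\eps)\rho(t)$. As $R=-\partial_t\log v$ and $\rho$ is nondecreasing,
\begin{equation}\label{frozen}
\Big|\log\frac{v(s,\theta,t')}{v(s,\theta,t)}\Big|\le C_\eps(T-t)\qquad\text{for }t_1\le t\le t'<T,\ s\ge(1+\eps)\rho(t').
\end{equation}

By \eqref{vbound} and interior estimates, the solutions $\ell^2v(\ell\sigma,\ell\xi_2,t)$ are precompact, as $\ell\to\infty$, in $C^\infty_\loc(\{\sigma>0,\ 0<t<T\})$. Their period in $\xi_2$ tends to $0$. So any limit $V$ depends only on $(\sigma,t)$ and solves $V_t=(\log V)_{\sigma\sigma}$. We call $V$ a \emph{tail limit}. It inherits the bounds \eqref{Lbound} and \eqref{vbound}, now for all $\sigma>0$. By interior estimates and scaling, $\log(\sigma^2V)$ and all its derivatives in $(\log\sigma,t)$ are bounded on $\RR\times[t_0,T)$. In particular $V$ extends smoothly to $t=T$. We write
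\[
V_a(\sigma,t)=2(t+a)/\sigma^2 .
\]

\begin{lem}\label{L:limit}
Let $u_0\in\X$ and $a\ge0$. The following are equivalent.
\begin{itemize}
\item[(A)] $sM_0(s)\to2a$ as $s\to\infty$.
\item[(B)] Every tail limit equals $V_a$. Equivalently, $s^2v(s,\theta,t)\to2(t+a)$ as $s\to\infty$, uniformly in $\theta$, for each $t\in(0,T)$.
\item[(C)] Every tail limit satisfies $V(\cdot,T)=V_a(\cdot,T)$.
\end{itemize}
\end{lem}

\begin{proof}
By \eqref{flux} and \eqref{Lbound}, $M_0=M(\cdot,t)+\partial_s\int_0^tL\,d\tau$ in the sense of distributions on $s>\rho(t)$. Let $\ell_k\to\infty$ produce the tail limit $V$. By dominated convergence, for each $t\in(0,T)$,
\begin{equation}\label{trace}
\ell_kM_0(\ell_k\sigma)\longrightarrow\int_\sigma^\infty V(\sigma',t)\,d\sigma'+\partial_\sigma\int_0^t\log V(\sigma,\tau)\,d\tau\qquad\text{in }\mathcal D'(0,\infty).
\end{equation}

\step{(B) implies (A).} For $V=V_a$ the right-hand side of \eqref{trace} is $2a/\sigma$. The left-hand side is monotone in $\sigma$, so the convergence is pointwise. Take $\sigma=1$.

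\step{(A) implies (B).} Put $E=\int_0^t\log(V/V_a)\,d\tau$ and $\xi=\log\sigma$. By \eqref{trace}, $E_{\sigma\sigma}=V-V_a$. Hence
\[
E_t=\log V-\log V_a=A\,(E_{\xi\xi}-E_\xi),\qquad A=\int_0^1\frac{d\mu}{\sigma^2(\mu V+(1-\mu)V_a)} .
\]
On $\RR\times[t_0,T)$ the coefficient $A$ lies between positive constants. By \eqref{Lbound}, $|E|\le Ct(1+|\log t|)$. The maximum principle for bounded solutions gives $|E|\le Ct_0(1+|\log t_0|)$ for $t\ge t_0$. Letting $t_0\to0$, we get $E\equiv0$ and $V=V_a$.

\step{(C) implies (B).} The function $Z=\log(V/V_a)$ vanishes at $t=T$ and satisfies
\[
Z_t=A\,\big(Z_{\xi\xi}-Z_\xi-2(e^Z-1)\big),\qquad A=\frac{e^{-Z}}{2(t+a)} .
\]
On $\RR\times[t_0,T]$ the coefficient $A$ is Lipschitz and lies between positive constants. The function $z=Z/\cosh\xi$ belongs to $C^1([t_0,T];H^2(\RR))$, and
\[
|z_t-(Az_\xi)_\xi|\le C(|z|+|z_\xi|),\qquad z(\cdot,T)=0 .
\]
Under these conditions $z\equiv0$, by the backward uniqueness theorem of Lions and Malgrange \cite{LM}. As $t_0$ is arbitrary, $V=V_a$. The converse implication is trivial.
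\end{proof}

\subsection{Proof of Theorem \ref{T3}}

Each of (i), (ii), (iii) implies $u_0\in\X$, by Theorem \ref{T2}. So the previous subsection applies. Condition (i) is (A) of Lemma \ref{L:limit}. We show that (B) implies (ii), that (ii) implies (iii), and that (iii) implies (C). Put $b=T+a$.

\step{(B) implies (ii).} We begin with the outer region. Use (B) at a fixed time close to $T$, and then \eqref{frozen} or \eqref{AB}. This gives, for every $\eps>0$,
\begin{equation}\label{outer}
\lim_{t\to T}\ \sup_{s\ge(1+\eps)\rho(t),\ \theta}|s^2v-2b|=0,\qquad\limsup_{t\to T}\ \sup_{s\ge\rho(t),\ \theta}s^2v\le2b .
\end{equation}

Next we determine $W$. The second statement in \eqref{outer} and \eqref{edge}, with $K$ arbitrarily large, give $\limsup\rho^2W\le2b$. On the curve $s=(1+\eps)\rho(t)$, Lemmas \ref{L:neck}(b) and \ref{L:h} give
\[
h\sim4/v\sim2(1+\eps)^2\rho^2/b .
\]
Since $\rho$ increases to infinity, Lemma \ref{L:h} yields $\limsup R(0,t)/\rho^2\le2(1+\eps)^2/b$. Letting $\eps\to0$, we conclude that
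\begin{equation}\label{W}
W\sim2b/\rho^2 .
\end{equation}

It now suffices to prove $u/(8b\K_\lambda)\to1$ along any sequence of points with $t\to T$. If $s-\rho(t)$ is bounded above, this follows from \eqref{cigar} and \eqref{W}. So assume $s-\rho(t)\to\infty$. Then $8b|x|^2\K_\lambda\sim2b/s^2$, and we must show $s^2v\to2b$. By \eqref{outer}, only a lower bound for $s\le(1+\eps)\rho$ is missing. In that range $F\ge-M/t\ge-C/\rho$, by \eqref{smooth} and \eqref{upper}. Thus $L(s,t)\ge L(\rho+K',t)-C\eps$ for any fixed $K'>0$. By Lemma \ref{L:neck}(b), \eqref{edge} and \eqref{W},
\[
\liminf s^2v\ge\frac{2b\,e^{-C\eps}}{1+e^{-2K'}} .
\]
Let $K'\to\infty$ and $\eps\to0$.

\step{(ii) implies (iii).} We have $\int\K_\lambda=\pi/(2\rho)$. Integrating (ii) and using \eqref{mass}, we get $\rho\sim b/(T-t)$, which is the last assertion of the theorem. At $x=0$, (ii) gives $W\sim2b/\rho^2$. Hence $\Rm\sim4/W\sim2b/(T-t)^2$.

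\step{(iii) implies (C).} By \eqref{minrate} and \eqref{speed}, $\rho\sim b/(T-t)$. Fix $\eps\in(0,1)$. For large $s$, define $t'=t'(s)$ by $s=(1+\eps)\rho(t')$, so that $t'\to T$ as $s\to\infty$. By \eqref{edge} and \eqref{GHP},
\[
M(s,t')=2(T-t')-O(W(t'))-O(\eps/s).
\]
So $sM(s,t')=2b+O(\eps)+o(1)$. By \eqref{frozen}, for each fixed $t\ge t_1$, the ratio $M(s,t)/M(s,t')$ lies between $e^{-C_\eps(T-t)}$ and $e^{C_\eps(T-t)}$. Therefore every tail limit satisfies
\[
\sigma\int_\sigma^\infty V(\sigma',t)\,d\sigma'=\big(2b+O(\eps)\big)\,e^{O(C_\eps(T-t))}.
\]
Letting $t\to T$ and then $\eps\to0$, we find $V(\sigma,T)=2b/\sigma^2$. This is (C). \qed

\section{Initial data in $\X^c$. Proof of Theorem \ref{T4}}\label{S4}

Let $u_0\in\X^c$. The claim about $\Rm$ is contained in Theorem \ref{T2}. If $u(\cdot,t)/\K_\lambda$ were bounded for some $t$ and $\lambda$, then $u(t)\in\X$, contrary to Corollary \ref{C:tails}.

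Now let $T$ and $\phi$ be given. For large $k$ put $t_k=T-4^{-k}$ and $s_k=k\,\phi(t_k)$. Choose a smooth positive radial datum of mass $4\pi T$ with $M_0(s_k)\ge2^{-k}$ for all large $k$. To do so, place a radial bump of mass $2\pi\,2^{-k}$ outside the disc of radius $e^{s_k}$ for each large $k$, and add a positive function carrying the remaining mass.

Suppose that $\Rm\le C\phi$ near $T$. Since $\phi\ge1$ is nondecreasing, \eqref{speed} gives $\rho\le C\phi$. So the function $\ell$ of Lemma \ref{L:back} satisfies $2\ell(t_k)\le C\phi(t_k)\le s_k$ for large $k$. Then
\[
2^{-k}\le M_0(s_k)\le M_0(2\ell(t_k))\le C\,4^{-k},
\]
which is false for large $k$. \qed

\begin{rem}
By Theorem \ref{T1} and \eqref{AB}, the metric has bounded curvature at each time close to $T$. Restarting the flow at such a time, we see that arbitrarily fast blow-up also occurs for complete initial metrics of bounded curvature.
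\end{rem}

\section{Appendix. A compactness lemma}

We use the inequality of Brezis and Merle \cite[Theorem 1]{BM}. If $g$ vanishes on the boundary of a disc $B\subset\RR^2$, $\Delta g\in L^1(B)$ and $0<\delta<4\pi$, then
\begin{equation}\label{BM}
\int_B\exp\Big(\frac{(4\pi-\delta)|g|}{\|\Delta g\|_{L^1(B)}}\Big)dx\le\frac{4\pi^2}{\delta}(\operatorname{diam}B)^2 .
\end{equation}

\begin{lem}\label{L:comp}
Let $D\subset\RR^2$ be open. Let $U_k$ be smooth positive solutions of $U_\tau=\Delta\log U$ in $D\times[-\tau_k,0]$, with $\tau_k\to\infty$. Assume that:
\begin{itemize}
\item[(a)] $\partial_\tau U_k\le\eps_kU_k$ with $0\le\eps_k\to0$, and $\int_D|\partial_\tau U_k|\le C$ at every time;
\item[(b)] $\log U_k(\cdot,0)\to f$ and $(\partial_\tau U_k(\cdot,0))_+\to0$ in $L^1_\loc(D)$, and the measure $-\Delta f$ has no atom of mass $\ge4\pi$.
\end{itemize}
Then a subsequence converges in $C^\infty_\loc(D\times(-\infty,0])$ to a positive solution.
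\end{lem}

\begin{proof}
\step{An elliptic fact.} Suppose that $f_k\to f$ and $(\Delta f_k)_+\to0$ in $L^1_\loc$, and that $-\Delta f$ has no atom of mass $\ge4\pi$. Then every point has a neighbourhood in which $e^{f_k}$ is bounded in $L^q$ for some $q>1$.

Indeed, $|\Delta f_k|$ converges vaguely to $-\Delta f$. So $\limsup\|\Delta f_k\|_{L^1(B)}<4\pi$ for a small disc $B$ around the point. Write $f_k$ as a harmonic function plus a function vanishing on $\partial B$. The harmonic part is bounded in $L^1(B)$, hence locally uniformly. The other part is controlled by \eqref{BM}.

\step{Integral bounds at earlier times.} By the elliptic fact and (b), $U_k(\cdot,0)$ is bounded in $L^1_\loc$. By (a), the same holds for $U_k(\cdot,\tau)$, locally uniformly in $\tau\le0$. Moreover
\[
\log U_k(\cdot,0)-\eps_k|\tau|\le\log U_k(\cdot,\tau)\le U_k(\cdot,\tau),
\]
so $\log U_k(\cdot,\tau)$ is also bounded in $L^1_\loc$, locally uniformly in $\tau$.

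Fix an integer $n\ge2$. The Laplacian of $\log U_k(\cdot,-n)$ is bounded in $L^1$, and its positive part is at most $\eps_kU_k$, which tends to $0$ in $L^1_\loc$. So a subsequence converges in $L^1_\loc$ to a superharmonic function $g$. By Fatou's lemma, $e^g\in L^1_\loc$. An atom of $-\Delta g$ of mass $\ge4\pi$ at $x_0$ would give $e^g\ge c|x-x_0|^{-2}$ near $x_0$, which is not integrable. So the elliptic fact applies, and $U_k(\cdot,-n)$ is bounded in $L^q$ near every point, for some $q>1$.

\step{Pointwise bounds.} The function $\Psi_k=\int_{-n}^{1-n}\log U_k\,d\tau$ is bounded in $L^1_\loc$ and satisfies
\[
-\Delta\Psi_k=U_k(\cdot,-n)-U_k(\cdot,1-n)\le U_k(\cdot,-n).
\]
So $\Psi_k$ is locally bounded above, uniformly in $k$. By (a), $\log U_k(\cdot,\tau)\le\Psi_k+n\eps_k$ for $1-n\le\tau\le0$. Thus $U_k$ is locally bounded above at these times, and so is $\Delta\log U_k\le\eps_kU_k$. The mean value inequality and the $L^1_\loc$ bound now give a local lower bound for $\log U_k$. Interior estimates and a diagonal argument in $n$ finish the proof.
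\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BS} M. Bonforte and N. Simonov, \emph{Fine properties of solutions to the Cauchy problem for a Fast Diffusion Equation with Caffarelli--Kohn--Nirenberg weights}, arXiv:2002.09967.

\bibitem{BM} H. Brezis and F. Merle, \emph{Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions}, Comm. Partial Differential Equations 16 (1991), 1223--1253.

\bibitem{Chen} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009), 363--382.

\bibitem{Chow} B. Chow, \emph{The Ricci flow on the 2-sphere}, J. Differential Geom. 33 (1991), 325--334.

\bibitem{Chu} S.-C. Chu, \emph{Type II ancient solutions to the Ricci flow on surfaces}, Comm. Anal. Geom. 15 (2007), 195--215.

\bibitem{DP95} P. Daskalopoulos and M. del Pino, \emph{On a singular diffusion equation}, Comm. Anal. Geom. 3 (1995), 523--542.

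\bibitem{DP07} P. Daskalopoulos and M. del Pino, \emph{Type II collapsing of maximal solutions to the Ricci flow in $\RR^2$}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 24 (2007), 851--874.

\bibitem{DH} P. Daskalopoulos and R. Hamilton, \emph{Geometric estimates for the logarithmic fast diffusion equation}, Comm. Anal. Geom. 12 (2004), 143--164.

\bibitem{DS06} P. Daskalopoulos and N. Sesum, \emph{Eternal solutions to the Ricci flow on $\RR^2$}, Int. Math. Res. Not. (2006), Art. ID 83610.

\bibitem{DS10} P. Daskalopoulos and N. Sesum, \emph{Type II extinction profile of maximal solutions to the Ricci flow in $\RR^2$}, J. Geom. Anal. 20 (2010), 565--591.

\bibitem{GT} G. Giesen and P. M. Topping, \emph{Existence of Ricci flows of incomplete surfaces}, Comm. Partial Differential Equations 36 (2011), 1860--1880.

\bibitem{Ham} R. S. Hamilton, \emph{The Ricci flow on surfaces}, Contemp. Math. 71 (1988), 237--262.

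\bibitem{HP} M. A. Herrero and M. Pierre, \emph{The Cauchy problem for $u_t=\Delta u^m$ when $0<m<1$}, Trans. Amer. Math. Soc. 291 (1985), 145--158.

\bibitem{Hui} K. M. Hui, \emph{Collapsing behaviour of a singular diffusion equation}, Discrete Contin. Dyn. Syst. 32 (2012), 2165--2185.

\bibitem{King} J. R. King, \emph{Self-similar behaviour for the equation of fast nonlinear diffusion}, Phil. Trans. Roy. Soc. London A 343 (1993), 337--375.

\bibitem{LM} J.-L. Lions and B. Malgrange, \emph{Sur l'unicit\'e r\'etrograde dans les probl\`emes mixtes paraboliques}, Math. Scand. 8 (1960), 277--286.

\bibitem{TY17} P. M. Topping and H. Yin, \emph{Sharp decay estimates for the logarithmic fast diffusion equation and the Ricci flow on surfaces}, Ann. PDE 3 (2017).

\bibitem{TY21} P. M. Topping and H. Yin, \emph{Smoothing a measure on a Riemann surface using Ricci flow}, arXiv:2107.14686.

\bibitem{TY24} P. M. Topping and H. Yin, \emph{Uniqueness of Ricci flows from nonatomic Radon measures on Riemann surfaces}, Proc. Lond. Math. Soc. 128 (2024).

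\bibitem{VER} J. L. V\'azquez, J. R. Esteban and A. Rodr\'iguez, \emph{The fast diffusion equation with logarithmic nonlinearity and the evolution of conformal metrics in the plane}, Adv. Differential Equations 1 (1996), 21--50.

\end{thebibliography}
\end{document}
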